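\documentclass[a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Cal}{\operatorname{Cal}}
\newcommand{\eps}{\varepsilon}

\title{Packing stability for convex domains and at the $C^{1,1}$ threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

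\begin{document}

\begin{abstract}
We prove ball packing stability and ellipsoid embedding stability for every compact, connected symplectic $4$-manifold whose boundary is locally the graph of a difference of convex functions. This covers $C^{1,1}$ boundaries, corners, and all convex bodies in $\R^4$. Edtmair proved stability for smooth boundaries and showed that it can fail for a boundary which is $C^{1,\alpha}$ for all $\alpha<1$, so our result is sharp on the H\"older scale. As an application, the error terms in the ECH Weyl law are bounded for all such domains in $\R^4$. The main new ingredient is a uniform bound on commutator length, up to Hofer-small errors, for Hamiltonians whose Hessian is dominated by that of a convex function.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Ball packing stability}

Let $X$ be a connected symplectic $4$-manifold of finite volume. The packing number $p_k(X)$ is the supremum of the fractions of its volume that can be covered by $k$ disjoint symplectic balls of equal size in $\Int X$. One says that \emph{ball packing stability} holds if $p_k(X)=1$ for all large $k$.

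Biran \cite{bir} discovered this phenomenon for closed rational $4$-manifolds, and Buse, Hind, and Opshtein \cite{bho} proved it for all closed $4$-manifolds. Cristofaro-Gardiner and Hind \cite{ch} showed that it fails for some bounded open subsets of $\R^4$. Edtmair then proved that it holds for compact $4$-manifolds with smooth boundary \cite[Theorem A]{edt}, and that it fails for a star-shaped domain whose boundary is $C^{1,\alpha}$ for every $\alpha<1$ \cite[Theorem C]{edt}.

In \cite[\S1.6]{edt}, Edtmair asks at which regularity stability sets in. He expects his method, which rests on a KAM theorem, to stop near $C^{4+\eps}$. He also asks whether stability holds for arbitrary convex domains. For convex toric domains it is known by work of Cristofaro-Gardiner, Magill, and McDuff \cite{cmm}. We answer both questions.

A compact subset $X$ of a symplectic $4$-manifold $(M,\omega)$ is a \emph{DC domain} if every point of $\partial X$ has smooth local coordinates in which
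\[
X=\{x_4\le h(x_1,x_2,x_3)\},
\]
where $h$ is a difference of two convex functions. The coordinates need not be symplectic. Examples are domains with $C^{1,1}$ boundary, manifolds with corners, polyhedra with Lipschitz boundary, and convex bodies.

\begin{introthm}[Ball packing stability]\label{A}
Let $X$ be a connected DC domain in a symplectic $4$-manifold. Then $p_k(X)=1$ for all sufficiently large $k$.
\end{introthm}

\begin{corollary*}
Ball packing stability holds for every compact, connected symplectic $4$-manifold with $C^{1,1}$ boundary, and for every bounded, nonempty, open convex subset of $\R^4$.
\end{corollary*}

Thus $C^{1,1}$ is the exact threshold on the H\"older scale. It also follows that the interior of Edtmair's counterexample is not symplectomorphic to a convex domain, as conjectured in \cite[\S1.6]{edt}.

\subsection{Ellipsoid embedding stability and smooth models}

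Let $p^E_a(X)$ be the supremum of the fractions of the volume of $X$ that can be covered by one symplectically embedded ellipsoid of aspect ratio $a$.

\begin{introthm}[Ellipsoid embedding stability]\label{B}
Let $X$ be a connected DC domain in a symplectic $4$-manifold. Then $p_a^E(X)=1$ for all sufficiently large $a$.
\end{introthm}

For compact, connected symplectic $4$-manifolds with smooth boundary, Theorems \ref{A} and \ref{B} are \cite[Theorems A and B]{edt}. We use that case as a black box. Both theorems follow at once from it and the next result.

\begin{introthm}[Smooth models]\label{C}
For every connected DC domain $X$ there is a compact, connected symplectic $4$-manifold $W$ with smooth boundary such that $\vol W=\vol X$ and every compact subset of $\Int W$ embeds symplectically into $\Int X$.
\end{introthm}

\subsection{Subleading asymptotics of the ECH Weyl law}

Let $c_k$ denote either the ECH capacities \cite{hut11} or their elementary alternative \cite{hut22}.

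\begin{introthm}[Subleading asymptotics]\label{D}
For every DC domain $X\subset\R^4$ we have $c_k(X)=2\sqrt{\vol(X)k}+O(1)$.
\end{introthm}

The smooth case is \cite[Theorem D]{edt}. The cases of $C^2$ boundary and of convex domains are raised in \cite[\S1.6]{edt}. For the alternative capacities the threshold $C^{1,1}$ is again sharp, by \cite[\S11]{edt}.

\subsection{Overview of the proofs and outline of the paper}

We start from an idea of \cite{edt}. If the holonomy of the boundary is a product of conjugates of standard maps, then the region below the boundary can be cut into standard pieces. Edtmair bounds the number of factors near the identity in the $C^\infty$ topology, using \cite{edtb}. We need a bound in a much weaker norm, but can tolerate errors that are small in the Hofer metric. Let $B_R\subset\R^2$ be the open disc of radius $R$ about the origin, and let $\cG_R$ be its group of compactly supported area preserving diffeomorphisms.

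\begin{introthm}[Commutator bound]\label{E}
For every $\Lambda>0$ there are $m$ and $R$ with the following property. Let $H$ be a Hamiltonian supported in $[0,1]\times B_1$ with $\iint H=0$. Suppose that there are smooth convex functions $P_t$ on $\overline B_4$ with
\[
-D^2P_t\le D^2H_t\le D^2P_t,\qquad \int_0^1\sup|\nabla P_t|\,dt\le\Lambda .
\]
Then the time-one map of $H$ is a Hofer limit in $\cG_R$ of products of $m$ commutators.
\end{introthm}

To prove this, we show that modulo boundedly many commutators each map in a suitable class can be traded for rescaled maps of the same class occupying half the area. An infinite repetition in the spirit of Mather \cite{mat}, combined with displacement as in \cite{bip}, then gives the bound. Section \ref{s2} sets this up.

Section \ref{s3} provides a Calder\'on--Zygmund decomposition along the flow. It uses maximal functions on tubes around trajectories, as in Yang \cite{yan}; compare also \cite{cd}. The gain in area, obtained in Section \ref{s4}, has two sources. For bounded Hessians, we translate short time segments of the flow at random, so that their derivatives cancel. Where the Hessian is large, convexity forces it to be nearly of rank one, a quantitative relative of Alberti's theorem \cite{alb}. An anisotropic rescaling then makes it cheap.

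In Sections \ref{s5} and \ref{s6} we move the rough part of the boundary holonomy into finitely many disjoint boxes and factor it there. Cutting along slits removes the dependence on the conjugating maps, and a saddle construction turns the slit domain into a connected smooth manifold. Section \ref{s7} proves Theorem \ref{D}.

\subsection{Discussion and open problems}

A DC boundary has finite total curvature, while the counterexample in \cite{edt} does not. Our proof uses convexity both to control trajectories and to find the rank one direction, and it does not settle the following question.

\begin{question}
Does packing stability hold for every compact, connected Lipschitz domain whose unit normal has bounded variation?
\end{question}

\section{Hamiltonian diffeomorphisms modulo commutators}\label{s2}

This section contains the repetition argument, Lemma \ref{swindle}, and a way to generate most of a Lipschitz map by a Hamiltonian with bounded Hessian, Proposition \ref{lusin}. In Sections \ref{s2}--\ref{s4}, $C$ and $c$ denote large and small positive universal constants.

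Hamiltonians on $\R^2$ are compactly supported, smooth in space, and piecewise smooth in $t\in[0,1]$. We write $\varphi_H^t$ for the flow of $J\nabla H_t=(\partial_yH_t,-\partial_xH_t)$, and set
\[
\varphi_H=\varphi_H^1,\qquad \Cal(H)=\iint H,\qquad [H]=\int_0^1\|D^2H_t\|_\infty\,dt .
\]
The number $\Cal(H)$ depends only on $\varphi_H$ and defines a homomorphism. By Smale's theorem \cite{sma} and Moser's argument, $\cG_R$ is weakly contractible and consists of Hamiltonian diffeomorphisms. Its Hofer norm, the infimum of $\int\|H_t\|_\infty dt$ over generating Hamiltonians supported in $B_R$, is conjugation invariant. The map $\varphi_K^{-1}\varphi_H$ is generated by $(H_t-K_t)\circ\varphi_K^t$.

We call $H$ \emph{normalized} if $\int H_t=0$ for every $t$. Suppose that $H$ is supported in $B_R$ and $\Cal(H)=0$. Subtracting $(\int H_t)\beta$, where $\beta$ is a bump of integral one in $B_{2R}\setminus\overline B_R$, normalizes $H$. This preserves $\varphi_H$ and multiplies $[H]$ by at most $C$.

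\subsection{Reductions}

If $e$ is an embedding of a closed disc with constant Jacobian $a>0$, write $e_*\varphi=e\varphi e^{-1}$, extended by the identity. This multiplies Hofer norms by at most $a$. We use two standard facts. Finitely many closed discs admit disjoint embeddings with prescribed constant Jacobians into any connected open set of larger total area. Two such families of embeddings into $B_R$ differ by an element of $\cG_R$.

For $\cA\subset\cG_1$, an \emph{$\cA$-configuration} is a finite product $\prod_i(e_i)_*\varphi_i$ with $\varphi_i\in\cA$ and disjoint discs $e_i(\overline B_1)$. Its \emph{weight} is the sum of the Jacobians.

A family $\cS$ \emph{reduces to $\cA$ with weight $w$} if there are $m,R$ such that every element of $\cS$ is a Hofer limit in $\cG_R$ of products $\gamma\alpha$. Here $\gamma$ is a product of $m$ commutators in $\cG_R$, and $\alpha$ is an $\cA$-configuration in $B_R$ of weight at most $w$. If no $\alpha$ is needed, we call $\cS$ \emph{short}. Two rules will be used constantly.
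\begin{itemize}
\item If $\cS_1,\cS_2$ reduce with weights $w_1,w_2$, then $\cS_1\cS_2$ reduces with weight $w_1+w_2$. Indeed, one commutator in a larger disc makes two configurations disjoint.
\item If $\cS\subset\cG_1$ reduces with weight $w$, then the $\cS$-configurations of weight at most $w'$ in a fixed disc reduce with weight $ww'$. Indeed, after a conjugation the $e_i$ extend to disjoint embeddings of $\overline B_R$, and commutators in disjoint discs combine into one.
\end{itemize}

\begin{lemma}\label{swindle}
If $\cA\subset\cG_1$ is bounded in the Hofer norm and reduces to itself with weight $1/2$, then $\cA$ is short.
\end{lemma}

\begin{proof}
Let $m,R$ be the constants of the reduction, and let $\varphi\in\cA$. Apply the reduction to $\varphi$, then to each map in the resulting configuration, and so on, $n$ times. We get a finite tree of maps $\varphi_v\in\cA$. Let $a_v$ be the product of the Jacobians from the root to $v$. The $a_v$ at depth $k$ sum to at most $2^{-k}$.

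Choose disjoint embeddings $E_v:\overline B_R\to B_{2R}$ with Jacobians $a_v$, the root embedding being the inclusion. Let $T_k$ be the product of the $(E_v)_*\varphi_v$ at depth $k$, and put $T=T_1\cdots T_n$. Up to an arbitrarily small Hofer error,
\[
T_0\cdots T_{n-1}=\gamma\, gTg^{-1},
\]
where $\gamma$ is a product of $m$ commutators and $g\in\cG_{2R}$. Indeed, the configurations produced inside the discs of the parents consist of the same maps, with the same Jacobians, as $T$. Since $T_0=\varphi$, this reads $\varphi=\gamma[g,T]T_n$. The Hofer norm of $T_n$ is $O(2^{-n})$.
\end{proof}

\subsection{Lipschitz maps}

Let $\varphi$ be an area preserving Lipschitz map, supported in a disc, with $\|D\varphi-I\|_\infty\le c$. It has a generating function $S\in C^{1,1}$, supported in the same disc and determined by
\[
\varphi(z-\tfrac12J\nabla S(z))=z+\tfrac12J\nabla S(z).
\]
Conversely, every $S$ with small Hessian defines such a map. At corresponding points, $|D^2S|$ and $|D\varphi-I|$ are comparable.

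\begin{lemma}\label{path}
If $\varphi\in\cG_R$ satisfies $|D\varphi-I|+|\varphi-\id|\,|D^2\varphi|\le b\le c$ everywhere, then $\varphi=\varphi_K$ with $K$ supported in $B_R$ and $[K]\le Cb$.
\end{lemma}

\begin{proof}
The isotopy with generating functions $tS$ has the Hamiltonian $K_t(z+\frac t2J\nabla S(z))=S(z)$. Hence $|D^2K_t|\le C(|D^2S|+|\nabla S||D^3S|)\le Cb$.
\end{proof}

We recall \emph{Lipschitz truncation}, which goes back to \cite{liu}. Let $S\in W^{2,2}$ and $f\in L^2$ be supported in $\overline B_R$, with $|D^2S|\le\lambda+f$. Then there is $S'\in C^{1,1}$ with $|D^2S'|\le C\lambda$ which agrees with $S$, together with its derivatives, off a set of area $C\|f\|_2^2/\lambda^2$. It is supported in the disc of radius $R+C\|f\|_2/\lambda$. One obtains $S'$ by Whitney extension from the set where the maximal function of $f$ is at most $\lambda$. Through generating functions, we can also truncate area preserving maps.

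\begin{proposition}\label{lusin}
Let $\varphi$ be an area preserving Lipschitz map supported in $B_R$, with $\|D\varphi-I\|_\infty\le\delta\le c$. There is a set $E$ of area $|E|\le C\delta^2R^2$ with the following property. For every $\eps>0$ there is a Hamiltonian $K$ supported in $B_{2R}$ with $[K]\le C\delta$ and $|\varphi_K-\varphi|\le\eps$ off $E$.
\end{proposition}

\begin{proof}
Rescale so that $R=1$. Put $u=\varphi-\id$, so that $\operatorname{div}u=-\det Du=O(\delta^2)$.

\emph{Step 1:} Suppose that $\Phi$ is area preserving and $\|D\Phi-I\|_\infty=O(\delta)$. Then $w=u\circ\Phi^{-1}$ satisfies $|Dw|\le2\delta$ and $\operatorname{div}w=O(\delta^2)$. On a disc containing its support, solve $\operatorname{div}e=\operatorname{div}w$ with $e\in W^{1,2}_0$ and $\|De\|_2\le C\|\operatorname{div}w\|_2$; see \cite{bog}. Write $w-e=J\nabla S$ and truncate $S$ at level $2\delta$. This gives a field $v=J\nabla S'$ with
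\[
\|Dv\|_\infty\le C_1\delta,\qquad \|D(v-w)\|_2\le C\delta^2 .
\]
The constant $C_1$ comes from the truncation alone.

\emph{Step 2:} Fix $n$ and put $\Phi_0=\id$. Obtain $\Phi_{k+1}$ from $\Phi_k$ by flowing for time $1/n$ along the field $v_k$ that Step 1 associates to $\Phi_k$. Throughout, $\|D\Phi_k-I\|_\infty\le2C_1\delta$ and the supports lie in $B_{1+C\delta}$. Moreover,
\[
\Phi_n-\varphi=\frac1n\sum_{k<n}(v_k-w_k)\circ\Phi_k+O(1/n)
\]
uniformly. A uniform subsequential limit $\Phi$ of the maps $\Phi_n$ therefore satisfies $\|D(\Phi-\varphi)\|_2\le C\delta^2$. By mollification, $\Phi$ is a uniform limit of maps $\varphi_K$ with $[K]\le C\delta$.

\emph{Step 3:} The derivative of $\varphi\Phi^{-1}$ differs from $I$ by $O(\delta)$ in $L^\infty$ and by $O(\delta^2)$ in $L^2$. Truncate this map at level $c\delta$. We get $\varphi'$ with $\|D\varphi'-I\|_\infty\le\delta/2$ and $\varphi=\varphi'\Phi$ off a set of area $C\delta^2$. Now iterate with $\varphi'$. The exceptional areas, the bounds on $[K]$, and the increments of the supports form geometric series, and the remainders tend uniformly to the identity.
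\end{proof}

\section{Decomposition along the flow}\label{s3}

The main result of this section, Theorem \ref{decomp}, splits a Hamiltonian diffeomorphism into a factor with bounded Hessian and factors supported on discs of controlled total area.

Let $Q$ be a closed elliptical disc and $Q^+$ its closed $1$-neighbourhood. Let $P_t$ be smooth convex functions on $Q^+$, and let $\sigma(t)\ge0$. Both may depend boundedly and measurably on $t$. We assume that
\begin{equation}\label{dom}
\pm D^2H_t\le 1_QD^2P_t+\sigma(t)I,\qquad \int_0^1\sigma\le\lambda\le c .
\end{equation}
Put $f_t=1_{Q^+}\Delta P_t$ and $\sM=\iint f$, and assume $\sM/\lambda\le c$. Write $\varphi^t=\varphi_H^t$. The \emph{stopping radius} is
\[
\tau(x)=\sup\Big\{r\ge0:\int_0^1\!\!\int_{B(\varphi^tx,r)}f_t\ge\lambda r^2\Big\}\le\sqrt{\sM/\lambda}.
\]
For a unit vector $e$, set
\[
m_e(x,r)=r^{-2}\int\!\!\int_{B(\varphi^tx,12r)}\partial_e^2P_t\,dt,
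\]
where $t$ ranges over the times at which the disc meets $Q$.

An \emph{$(x,r)$-piece} is a normalized Hamiltonian $F$ supported in $B_1$ such that $\pm D^2F_t\le D^2P'_t+\sigma'(t)I$ on $\overline B_2$, for some convex $P'_t$ and $\sigma'\ge0$ with
\begin{equation}\label{piece}
\int_0^1\big(\sup|\nabla P'_t|+\sigma'\big)dt\le C\lambda,\qquad \int_0^1\!\!\int_{B_2}\partial_e^2P'_t\le m_e(x,r)\quad\text{for all }e.
\end{equation}
If $P=0$, a piece has $[F]\le C\lambda$. A \emph{product of pieces} at $(x_i,r_i)_i$ is a product of at most $C$ configurations in which each index $i$ is used at most twice. Each time, it contributes the time-one map of an $(x_i,r_i)$-piece, placed by $w\mapsto x_i+6r_iw$.

\begin{theorem}\label{decomp}
Suppose that $H$ is supported in $Q\subset B_R$, with $R\ge1$ and $\Cal(H)=0$, and that $A=\sM/\lambda+\lambda^2R^2\le c$. Then $\varphi_H$ is a Hofer limit in $\cG_{CR}$ of maps $\varphi_K\alpha$ of the following kind. The Hamiltonian $K$ is supported in $B_{CR}$, with $[K]\le C\lambda$ and $\Cal(K)=0$. The map $\alpha$ is a product of pieces at $(x_i,r_i)_i$, where the discs $B(x_i,r_i/4)$ are disjoint, $\tau(x_i)\le r_i\le10^{-3}$, and $\sum r_i^2\le CA$.
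\end{theorem}

We first prove three lemmas.

\begin{lemma}\label{osc}
If $P$ is convex and $\pm D^2H\le D^2P+\sigma I$ on $B(x,2r)$, then the oscillations of $\nabla P$ and $\nabla H$ on $B(x,r)$ are at most $Cr\big(\sigma+r^{-2}\int_{B(x,2r)}\Delta P\big)$.
\end{lemma}

\begin{proof}
Let $u$ be convex with $u(x)=0$ and $\nabla u(x)=0$. Then $0\le u\le2r\,\partial_ru$ on $\partial B(x,2r)$, so the mean of $u$ on this circle is at most $C\int\Delta u$. Subharmonicity bounds $u$ by $C\int\Delta u$ on $B(x,3r/2)$. Convexity then bounds $r|\nabla u|$ on $B(x,r)$ in the same way. Apply this to $P$ and to $P+\sigma|z|^2/2+H$.
\end{proof}

Put $a_{x,r}(t)=\sigma(t)+r^{-2}\int_{B(\varphi^tx,r)}f_t$, so that $\int a_{x,r}\le2\lambda$ for $r\ge\tau(x)$. For $r\le1/6$, the oscillation of $\nabla H_t$ on $B(\varphi^tx,2r)$ is at most $Cr\,a_{x,4r}(t)$. A continuity argument gives, for $\tau(x)\le r\le1/6$:
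\begin{equation}\label{coh}
\text{if $|\varphi^ty-\varphi^tx|\le r$ for one $t$, then $\varphi^ty-\varphi^tx$ varies by at most $C\lambda r$ over $[0,1]$.}
\end{equation}

Fix a small $r_0>0$. For a bounded function $u\ge0$, let
\[
\widehat u(y)=\max\Big\{r_0,\ \sup_x\big(u(x)-10^{-3}|x-y|\big)\Big\}.
\]

\begin{lemma}\label{area}
We have $|\{\widehat\tau>r_0\}|\le C\sM/\lambda$. If $u$ is $\Lambda$-Lipschitz with $\Lambda\ge1$, and $u\le r_0/2$ off $E$, then $|\{\widehat u>r_0\}|\le C\Lambda^2|E|$.
\end{lemma}

\begin{proof}
The set $\{\widehat u>r_0\}$ is covered by the discs $B(x,10^3u(x))$ with $u(x)>r_0$. By Vitali's lemma it suffices to bound $\sum u(x)^2$ over a disjoint subfamily. For $u=\tau$, the discs $B(\varphi^tx,\tau(x))$ are disjoint at all times by \eqref{coh}, so $\lambda\sum\tau(x)^2\le\sM$. In the second case, $B(x,u(x)/2\Lambda)\subset E$.
\end{proof}

A \emph{gauge} is a $10^{-3}$-Lipschitz function $\rho:\R^2\to[r_0,10^{-3}]$ with $\rho\ge\tau$ and $\Omega=\{\rho>r_0\}$ bounded. When $r_0$ and $|\Omega|$ are small, the upper bound $10^{-3}$ is automatic.

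\begin{lemma}\label{cz}
For every gauge $\rho$ there are Hamiltonians $G,H'$ with the same Calabi invariant as $H$, supported within distance $1$ of the support of $H$, such that:
\begin{enumerate}
\item $\|H'_t-H_t\|_\infty\le C(\|f\|_\infty+\sigma(t))r_0^2$.
\item $\varphi_{H'}=\varphi_G\alpha$, where $\alpha$ is a product of pieces at $(x_i,r_i)_i$ with $r_i=\rho(x_i)$, and the $B(x_i,r_i/4)$ are disjoint subsets of $\Omega$.
\item $|\varphi_G-\varphi_H|\le C\lambda\rho$, \ $|D\varphi_G-I|\le C\lambda$, and $|D^2\varphi_G|\le C\lambda/\rho$.
\item If $P=0$ and $|\varphi_H-\id|\le\lambda^2\rho$, then $|\varphi_G-\id|\le C\lambda^2\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: A moving partition of unity.} Choose a maximal disjoint family of discs $B(x_i,r_i/4)$ with $r_i=\rho(x_i)$, and put $\gamma_i(t)=\varphi^tx_i$. The discs $B(x_i,0.6r_i)$ cover the plane. By \eqref{coh}, so do the discs $B(\gamma_i(t),r_i)$, for every $t$.

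Call $i,j$ neighbours if $|x_i-x_j|\le100\max(r_i,r_j)$. In that case $0.9\le r_i/r_j\le1/0.9$, so each index has at most $C$ neighbours. Colour the indices with at most $C$ colours so that distinct neighbours have different colours. If $B(\gamma_j(t),2r_j)$ ever meets $B(\gamma_i(t),20r_i)$, then $i,j$ are neighbours, by \eqref{coh}.

Fix a bump $\zeta\ge0$, equal to $1$ on $B_1$ and supported in $B_2$. Dividing the functions $\zeta((z-\gamma_i(t))/r_i)$ by their sum gives a partition of unity $\chi_i$ with spatial derivatives $|D^k\chi_i|\le C_kr_i^{-k}$. Let $\ell_{i,t}$ be the affine function with gradient $\nabla H_t(\gamma_i(t))$ for which
\[
b_i=\chi_i(H-\ell_i)
\]
is normalized. Put $a_i=a_{x_i,100r_i}$. For a set $I$ of indices, let
\[
H_I=H-\sum_{j\in I}b_j=\Big(1-\sum_{j\in I}\chi_j\Big)H+\sum_{j\in I}\chi_j\ell_j .
\]
By Lemma \ref{osc}, on $B(\gamma_i(t),20r_i)$ we have
\begin{equation}\label{local}
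|H_I-\ell_i|+r_i|\nabla(H_I-\ell_i)|\le Ca_ir_i^2,\qquad D^2H_I=\Big(1-\sum_{j\in I}\chi_j\Big)D^2H+O(a_i).
\end{equation}
Since $\dot\gamma_i=J\nabla\ell_i$, a trajectory of $H_I$ that visits $B(\gamma_i(t),10r_i)$ moves by at most $C\lambda r_i$ relative to $\gamma_i$.

\emph{Step 2: Proof of (1) and (3).} Let $G=\sum\chi_j\ell_j$. On $B(\gamma_i(t),20r_i)$ we have $|D^kG|\le Ca_ir_i^{2-k}$ for $k=2,3$. Step 1 and Gronwall's inequality give (3). Call $i$ \emph{large} if $r_i>2r_0$, so that $B(x_i,r_i/4)\subset\Omega$. Set $H'=G+\sum_{i\text{ large}}b_i$. Then $H-H'$ is the sum of the remaining $b_i$, which gives (1).

\emph{Step 3: Proof of (2).} Pass from $G$ to $H'$ by adding the large $b_i$ one colour at a time. Let $H^-,H^+$ be two consecutive Hamiltonians. Then $\varphi_{H^-}^{-1}\varphi_{H^+}$ is generated by the sum of the functions $b_i\circ\varphi^t_{H^-}$ of that colour. These are supported in the disjoint discs $B(x_i,3r_i)$.

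Take a cutoff $\xi:B_1\to[0,1]$ equal to $1$ on $B_{5/6}$. Define
\[
F_i(t,w)=(6r_i)^{-2}\xi(w)\big((H^-_t-\ell_{i,t})(\gamma_i(t)+6r_iw)-k_i(t)\big),
\]
where $k_i(t)=O(a_ir_i^2)$ normalizes $F_i$. Let $\tilde b_i(t,w)=(6r_i)^{-2}b_i(t,\gamma_i(t)+6r_iw)$. In the moving coordinate $w$, the flow of $H^-$ agrees with that of $F_i$ on all trajectories meeting the support of $\tilde b_i$. So the $i$-th factor of $\varphi_{H^-}^{-1}\varphi_{H^+}$ is a rescaled copy of $\varphi_{F_i}^{-1}\varphi_{F_i+\tilde b_i}$.

Both $F_i+\tilde b_i$ and the time reversal of $-F_i$ are $(x_i,r_i)$-pieces. Indeed, let $\sigma'=Ca_i$. Let $P'_t(w)$ be $(6r_i)^{-2}P_t(\gamma_i(t)+6r_iw)$ minus its linear part at $0$, or zero if $B(\gamma_i(t),12r_i)$ misses $Q$. The required bounds follow from \eqref{local} and Lemma \ref{osc}.

\emph{Step 4: Proof of (4).} Fix $i$ and write $\overline u(y)=\int_0^1u_t(y-x_i+\gamma_i(t))\,dt$. Since $|D^2H_t|$ and $|D^2G_t|$ are at most $C\sigma(t)$, Step 1 gives
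\[
\varphi_H-\id=J\nabla\overline H+O(\lambda^2r_i)\ \text{ on }B(x_i,10r_i),\qquad \varphi_G-\id=J\nabla\overline G+O(\lambda^2r_i)\ \text{ on }B(x_i,r_i).
\]
Use the norm $\sup|u|+r_i\sup|\nabla u|$ on these discs. By hypothesis, $\overline H$ is within $C\lambda^2r_i^2$ of a constant.

In the moving frame, $G_t=\Pi_tH_t$ for a bounded linear operator $\Pi_t$ that fixes affine functions. This operator depends on $t$ only through the vectors $\gamma_j(t)-\gamma_i(t)$ of neighbours, which vary by $O(\lambda r_i)$. Hence $(\Pi_t-\Pi_0)H_t=(\Pi_t-\Pi_0)(H_t-\ell_i)$ has norm at most $C\lambda\sigma(t)r_i^2$. Thus $\overline G=\Pi_0\overline H+O(\lambda^2r_i^2)$, and $|\nabla\overline G|\le C\lambda^2r_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{decomp}]
Apply Lemma \ref{cz} with the gauge $\rho_1=\widehat\tau$ to get $G_1$. Proposition \ref{lusin} gives $K_1$ with $[K_1]\le C\lambda$ such that the $C$-Lipschitz function
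\[
u=|\varphi_{K_1}-\varphi_{G_1}|/\lambda
\]
is at most $r_0/2$ off a set of area $C\lambda^2R^2$. Put $\rho_2=\max(\rho_1,\widehat u)$. By Lemma \ref{area}, $|\{\rho_2>r_0\}|\le CA$.

Let $\widetilde H$ run $H$ and then $K_1$ backwards. It satisfies \eqref{dom} with $C\lambda$ in place of $\lambda$, and with $P=0$ during the second part. Thus $\rho_2$ is a gauge for $\widetilde H$, and pieces for $\widetilde H$ are pieces for $H$, with a larger constant in \eqref{piece}. Moreover,
\[
|\varphi_{\widetilde H}-\id|\le C|\varphi_H-\varphi_{K_1}|\le C\lambda\rho_2 .
\]
Apply Lemma \ref{cz} to $\widetilde H$ and $\rho_2$, obtaining $G_2$ and $\alpha$. By (3) and Lemma \ref{path}, $\varphi_{G_2}=\varphi_{K_2}$ with $[K_2]\le C\lambda$. By (1), $\varphi_{K_1}\varphi_{K_2}\alpha$ tends to $\varphi_H$ as $r_0\to0$. Finally, $\Cal(K_2)=\Cal(\widetilde H)=-\Cal(K_1)$, so the concatenation of $K_2$ and $K_1$ is the required $K$.
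\end{proof}

\section{Proof of the commutator bound}\label{s4}

We prove Theorem \ref{E}, beginning with bounded Hessians.

\begin{proposition}\label{lip}
For all $R$ and $\Lambda$, the maps $\varphi_K$ with $K$ supported in $B_R$, $[K]\le\Lambda$, and $\Cal(K)=0$ form a short family.
\end{proposition}

\begin{proof}
Let $\cP_\delta$ consist of the time-one maps of normalized Hamiltonians supported in $B_1$ with $[H]\le\delta$. After normalizing, rescaling, and subdividing time, it suffices to show that one $\cP_\delta$ is short. Let $L$ be large, $\delta=L^{-10}$, and $N=\lceil\delta^{-4}\rceil$. We verify the hypothesis of Lemma \ref{swindle} for $\cP_\delta$.

\emph{Step 1: Random translations.} Given $H$, cut $[0,1]$ into $N$ intervals $I_k$, each contributing at most $\delta/N$ to $[H]$. Let $\varphi_k$ be the flow across $I_k$. Choose independent random vectors $v_k$ with density $\eta_L=L^{-2}\eta(\cdot/L)$, where $\eta$ is a fixed smooth probability density supported in $B_1$. Put $H^*_t=H_t(\cdot-v_k)$ on $I_k$. The map $\varphi^*=\varphi_{H^*}$ differs from $\varphi_H$ by $N$ commutators in $\cG_{L+2}$.

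Fix $x$, and let $y_k$ be its position at the beginning of $I_k$. This depends only on $v_1,\dots,v_{k-1}$. We have
\[
D\varphi^*(x)-I=\sum_kA_k+O(\delta^2),\qquad A_k=(D\varphi_k-I)(y_k-v_k),\qquad |A_k|\le2\delta/N .
\]
The conditional expectation of $A_k$ is $\eta_L*D(\varphi_k-\id)$, evaluated at $y_k$. Integrating by parts and using that the flow preserves area, we find that it equals
\[
\int_{I_k}J(D^2\eta_L*H_t)(y_k)\,dt+O(\delta^2/N^2).
\]
Since $\int H_t=0$ and $|D^3\eta_L|\le CL^{-5}$, this is $O(\delta^{3/2}/N)$. The martingale differences are orthogonal, so
\[
|D\varphi^*-I|\le C\delta^{3/2}+Z,\qquad \mathbb E\,Z(x)^2\le C\delta^2/N .
\]
Fix the $v_k$ so that $\int_{B_{L+1}}Z^2\le C\delta^6L^2$.

\emph{Step 2: A cheaper path.} Truncate $\varphi^*$ at level $C\delta^{3/2}$ and apply Proposition \ref{lusin}. We get a set $E$ with $|E|\le C\delta^3L^2$, and Hamiltonians $K$ supported in $B_{CL}$ with $[K]\le C\delta^{3/2}$, such that $\varphi_K$ is as close as we like to $\varphi^*$ off $E$.

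Let $\widetilde H$ run $H^*$ and then $K$ backwards. It satisfies \eqref{dom} with $P=0$ and $\lambda=2\delta$. The function $u=|\varphi_{\widetilde H}-\id|/\lambda^2$ is $C/\delta$-Lipschitz, and we can arrange $u\le r_0/2$ off $E$. Apply Lemma \ref{cz} with $\rho=\widehat u$. By Lemma \ref{area}, $|\Omega|\le C\delta L^2$. Every piece is a product of at most $C$ elements of $\cP_\delta$, so the resulting maps $\alpha$ reduce to $\cP_\delta$ with weight $C\delta L^2$.

By (3) and (4), $|\varphi_G-\id|\le C\delta^2\rho$ and $|D^2\varphi_G|\le C\delta/\rho$. Taylor's formula with step $\delta^{1/2}\rho$ gives $|D\varphi_G-I|\le C\delta^{3/2}$. By Lemma \ref{path}, $\varphi_K\varphi_G=\varphi_{K'}$, where $K'$ is supported in $B_{CL}$ and
\[
[K']\le C\delta^{3/2},\qquad \Cal(K')=0 .
\]
As $r_0\to0$, the maps $\varphi_{K'}\alpha$ tend to $\varphi^*$.

\emph{Step 3: Stacking.} Take a partition of unity on $B_{CL}$ by at most $CL^2$ functions $\chi_j$ with bounded derivatives, each supported in a disc of radius $1/400$. The partial sums $K^j=\sum_{i\le j}\chi_iK'$ satisfy $\int\|K^j_t\|_{C^2}dt\le CL^2\delta^{3/2}$, so their trajectories are very short. Hence $\varphi_{K^{j-1}}^{-1}\varphi_{K^j}$ is unchanged if both Hamiltonians are multiplied by a suitable cutoff supported in the concentric disc of radius $1/100$.

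Translate all these discs to the origin, at the price of one commutator each, and concatenate. The resulting Hamiltonian is supported in $B_{1/100}$, has Calabi invariant zero, and has $[\,\cdot\,]\le CL^4\delta^{3/2}=C\delta/L$. After normalization it generates a copy of an element of $\cP_\delta$ on $B_{1/50}$. Altogether, $\cP_\delta$ reduces to itself with weight $50^{-2}+CL^{-8}<1/2$.
\end{proof}

The next lemma says that on most of the discs in Theorem \ref{decomp}, the Hessian of $P$ is nearly of rank one.

\begin{lemma}\label{round}
In Theorem \ref{decomp}, suppose that $Q=\overline B_1$, $\sigma=0$, and $\int\sup_{B_2}|\nabla P_t|\,dt\le\lambda^2$. Let $0<\theta<1$, and call $i$ \emph{round} if $m_e(x_i,r_i)\ge\theta\lambda$ for all $e$. Then
\[
\sum_{i\text{ round}}r_i^2\le C\theta^{-4}\lambda^2 .
\]
\end{lemma}

\begin{proof}
For round $i$, let $\gamma_i(t)=\varphi^tx_i$ and $U_i(t)=\overline B(\gamma_i(t),12r_i)$. Since $Q$ is invariant, $U_i(t)$ meets $Q$ at all times. Let $o_i(t)$ be the oscillation of $\nabla P_t$ on $U_i(t)$. By Lemma \ref{osc}, $\int o_i\le C\lambda r_i$.

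Let $Z_i$ be the closed convex hull of the vectors $\int\nabla P_t(z(t))\,dt$, over all measurable choices $z(t)\in U_i(t)$. Its width in direction $e$ is
\[
\int_0^1\operatorname{osc}_{U_i(t)}\partial_eP_t\,dt\ge\frac{r_i}{24}\,m_e(x_i,r_i)\ge\frac{\theta\lambda r_i}{24}.
\]
A planar convex set of minimal width $w$ contains a disc of radius $w/3$. So $Z_i$ contains a disc $\overline B(p_i,c_1\theta\lambda r_i)$, where $c_1=1/72$ and $|p_i|\le\lambda^2$.

Let $i,j$ be round, with $d=|x_i-x_j|\ge12(r_i+r_j)$. For $z\in U_i(t)$, convexity gives
\[
P_t(\gamma_j)-P_t(\gamma_i)\ge\langle\nabla P_t(z),\gamma_j-\gamma_i\rangle-12r_io_i .
\]
Adding the symmetric inequality for $z'\in U_j(t)$, we get
\[
\langle\nabla P_t(z')-\nabla P_t(z),\gamma_j-\gamma_i\rangle\ge-12(r_io_i+r_jo_j).
\]
We also have
\[
|(\gamma_j-\gamma_i)-(x_j-x_i)|\le C\lambda d,\qquad \int|\nabla P_t(z')-\nabla P_t(z)|\,dt\le C\lambda d .
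\]
For $d\le1/100$ these bounds follow from \eqref{coh} and Lemma \ref{osc}. For larger $d$ they follow from $\int\sup_{B_2}(|\nabla H_t|+|\nabla P_t|)\,dt\le C\lambda^2$. Integrating in time, we obtain for all $q\in Z_i$ and $q'\in Z_j$
\[
\langle q'-q,x_j-x_i\rangle\ge-C_1\lambda(r_i^2+r_j^2)-C_1\lambda^2d^2 .
\]
Put $e=(x_j-x_i)/d$, and take $q=p_i+c_1\theta\lambda r_ie$ and $q'=p_j-c_1\theta\lambda r_je$. For $w_i=p_i+C_1\lambda^2x_i$ it follows that
\[
|w_j-w_i|\ge\tfrac12c_1\theta\lambda(r_i+r_j)\qquad\text{whenever }d\ge C_2(r_i+r_j)/\theta .
\]

By Vitali's lemma, choose round indices for which the discs $B(x_i,C_2r_i/\theta)$ are disjoint and their triples cover all such discs. For the chosen indices, the discs $B(w_i,c_1\theta\lambda r_i/2)$ are disjoint and lie in $B_{C\lambda^2}$. So $\sum r_i^2\le C\theta^{-2}\lambda^2$ over the chosen indices. Since all the discs $B(x_i,r_i/4)$ are disjoint, passing to all round indices costs a factor $C\theta^{-2}$.
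\end{proof}

\begin{proof}[Proof of Theorem \ref{E}]
Let $\cA_\mu$ consist of the time-one maps of normalized Hamiltonians supported in $B_1$ that satisfy $\pm D^2H_t\le D^2P_t$ on $\overline B_2$, with $P_t$ convex and $\int\sup|\nabla P_t|\,dt\le\mu$. This family is Hofer bounded by Lemma \ref{osc}. After normalizing, rescaling, and subdividing time, it suffices to show that one $\cA_\mu$ is short. Let $\kappa$ be small, and put
\[
\theta=\kappa^2,\qquad \lambda=\kappa^{10},\qquad \mu=C_3\lambda/\kappa,
\]
where $C_3$ is a sufficiently large universal constant.

Each element of $\cA_\mu$ is a product of $\lceil\mu/\lambda^2\rceil$ elements of $\cA_{\lambda^2}$. Apply Theorem \ref{decomp} to one of these, with $Q=\overline B_1$ and threshold $\lambda$. Then $\sum r_i^2\le C\lambda$. The factors $\varphi_K$ form a short family by Proposition \ref{lip}. The pieces with round index generate elements of $\cA_{C\lambda}\subset\cA_\mu$. By Lemma \ref{round}, their total weight is at most $C\kappa^{-8}\lambda^2$.

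Now let $F$ be a piece whose index is not round. After a rotation, \eqref{piece} gives
\[
\iint_{B_2}\partial_x^2P'\le\kappa^2\lambda,\qquad \iint_{B_2}\partial_y^2P'\le C\lambda .
\]
Conjugate by $T(x,y)=(x,y/\kappa)$. The new Hamiltonian $\kappa^{-1}F(t,x,\kappa y)$ is supported in $Q=T(\overline B_1)$, and $Q^+\subset T(\overline B_2)$. It satisfies \eqref{dom} with the convex functions $\kappa^{-1}P'_t(x,\kappa y)$ and the threshold $\lambda'=C\lambda/\kappa$. The corresponding mass is
\[
\sM'\le\iint_{B_2}\big(\kappa^{-2}\partial_x^2P'+\partial_y^2P'\big)\le C\lambda .
\]
Apply Theorem \ref{decomp} again, with $R=2/\kappa$ and
\[
A\le C(\kappa+\lambda^2\kappa^{-4})\le C\kappa .
\]
The new pieces generate elements of $\cA_{C\lambda'}\subset\cA_\mu$, and Proposition \ref{lip} again disposes of $\varphi_K$. Conjugating back multiplies weights by $\kappa$. So the maps $\varphi_F$ reduce to $\cA_\mu$ with weight $C\kappa^2$.

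In total, $\cA_\mu$ reduces to itself with weight at most
\[
C\frac{\mu}{\lambda^2}\big(\kappa^{-8}\lambda^2+\lambda\kappa^2\big)\le C\kappa .
\]
For small $\kappa$, Lemma \ref{swindle} applies.
\end{proof}

\section{Graphs and slits}\label{s5}

Here we collect the four-dimensional tools for Theorem \ref{C}. The main one is Lemma \ref{slit}, which replaces a slit domain by a smooth manifold. From now on, Hamiltonians are smooth in all variables.

Give $\R^4$ coordinates $(s,t,z)$, where $z=(x,y)$, and the form $ds\wedge dt+dx\wedge dy$. The characteristics on a graph $s=h(t,z)$ project to the trajectories of $h$. As in \cite[\S4]{edt}, the map
\[
f_h(s,t,z)=(s+h(t,\varphi_h^tz),t,\varphi_h^tz)
\]
is symplectic. It takes the graph of $\kappa$ to the graph of $h\#\kappa=h+\kappa_t\circ(\varphi^t_h)^{-1}$, whose flow is $\varphi_h^t\varphi_\kappa^t$. The following lemma is a local form of the isotopy lemma for subgraphs in \cite[\S4]{edt}.

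\begin{lemma}\label{slide}
Let $h_\lambda$ be a smooth family of compactly supported Hamiltonians on $I\times\R^2$, where $I$ is a compact interval. Suppose that $h_\lambda$ is independent of $\lambda$ near $\partial I$, and that its flow across $I$ is independent of $\lambda$. Then there are functions $a_\lambda$ on the graphs, vanishing near $\partial I$ and on all characteristics that miss the support of $\partial_\lambda h_\lambda$, with the following property. Any smooth family of compactly supported extensions $A_\lambda$ generates an isotopy which carries the graphs to one another.
\end{lemma}

\begin{proof}
Integrate $\partial_\lambda h_\lambda$ along the characteristics, starting from the initial time, to define $a_\lambda$. The standard variation formula reads $\partial_\lambda\varphi^t_{h_\lambda}=J\nabla a_\lambda(t,\cdot)\circ\varphi^t_{h_\lambda}$. So $a_\lambda$ is constant at the final time, and hence zero. The derivative of $s-h_\lambda$ along the Hamiltonian field of $A_\lambda$ equals the derivative of $a_\lambda$ along $\partial_t+J\nabla h_\lambda$, which is $\partial_\lambda h_\lambda$.
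\end{proof}

\begin{lemma}\label{depth}
Let $\kappa,\kappa'$ be compactly supported in $\Int I\times B_R$, bounded in absolute value by $T\ge1$, and with the same flow across $I$. Then a Hamiltonian diffeomorphism supported in $(-5T,5T)\times I\times B_R$ takes $\{s\le\kappa\}$ to $\{s\le\kappa'\}$.
\end{lemma}

\begin{proof}
Write $\kappa'=\kappa\#\ell$, where $|\ell|\le2T$ and $\ell$ generates a loop in $\cG_R$. Choose a smooth contraction of this loop. First deform $\ell$ by rescaling to $\eps^2\ell(t,z/\eps)$, and then follow the rescaled contraction. For small $\eps$, all the resulting Hamiltonians $\ell_\lambda$ are bounded by $2T$. Apply Lemma \ref{slide} to $\kappa\#\ell_\lambda$.
\end{proof}

\begin{lemma}\label{slit}
Let $Y$ be a compact, connected symplectic $4$-manifold with smooth boundary. Suppose that near a box $\{|s|\le d,\ |t|\le\eps,\ |z|\le2R\}$ it is given by $s\le\beta(t,z)$. Here $|\beta|<d'<d$, and $\beta$ is supported in $I'\times B_R$ for a compact interval $I'\subset(-\eps,\eps)$. Let $\Gamma$ be a smooth embedded arc in $\Delta=(-d,0]\times(-\eps,\eps)$ which meets $\{s=0\}$ exactly at its ends, is vertical near them, and encloses $[-d',0]\times I'$.

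Then there is a compact, connected symplectic manifold $W$ with smooth boundary whose interior is symplectomorphic to an open subset of full measure in
\[
\Int Y\setminus(\Gamma\times\overline B_R).
\]
The construction changes nothing outside the box.
\end{lemma}

\begin{proof}
\emph{Step 1: A saddle.} Let $\Pi=\{s<0\}$ be the open half plane, with coordinate $w=(s,t)$. Choose a short segment $\Gamma'\subset\Int\Delta$ just outside the region enclosed by $\Gamma$. Band surgery between $\Gamma$ and $\Gamma'$ produces two disjoint arcs $\gamma_1,\gamma_2$, each with one end on $\partial\Pi$ and one free end. Let $\Sigma\subset\Delta\times[0,3R/2)$ be the corresponding smooth saddle cobordism. We take it to be a product near the ends of the arcs, with slices $\Gamma\cup\Gamma'$ near $[0,R]$ and $\gamma_1\cup\gamma_2$ over $[5R/4,3R/2)$. Its preimage $S$ under $(w,z)\mapsto(w,|z|)$ is a smooth hypersurface containing $\Gamma\times\overline B_R$.

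Cut the part of $Y$ over $|z|<3R/2$ in a neighbourhood of the box along $S$. The result has smooth boundary except along six edges $\{w_0\}\times B_{3R/2}$. There it is the product of $B_{3R/2}$ with a sector of angle $\alpha=\pi/2$ or $2\pi$. At each edge, use the polar chart
\[
(r,\vartheta)\mapsto(\sqrt{\alpha/\pi}\,r,\ \pi\vartheta/\alpha)
\]
on the sector. This chart is area preserving, and smooth up to the boundary away from the vertex. We obtain a symplectic manifold $W_{\rm in}$ with smooth boundary.

\emph{Step 2: Closing up.} The same charts turn $\overline\Pi$, cut along $\gamma_1\cup\gamma_2$, into a smooth half plane $\Pi'$. By Moser's argument there is an area preserving diffeomorphism $j:\overline\Pi\to\Pi'$ equal to the identity outside a closed rectangle $\Delta_0\subset\Delta$. We may assume that $\Delta_0$ contains the origin, $\Gamma$, and all the slices of $\Sigma$.

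Let $W_{\rm out}$ be $Y$ with the part of the box over $|z|\le5R/4$ removed. Glue it to $W_{\rm in}$ by $j\times\id$ over $5R/4<|z|<3R/2$, and by the identity outside the box. This gives a compact manifold $W$ with smooth boundary. It is connected, because the saddle joins the region enclosed by $\Gamma$ to the rest.

\emph{Step 3: The embedding.} On the interior of $W_{\rm in}$ use the inclusion. To extend it, regard $j$ as an embedding $\Pi\to\Pi$ with image of full measure. Write $dx\wedge dy=d\mu\wedge d\vartheta$, where $\mu=|z|^2/2$. Choose a smooth function $l(\mu)\in[0,1]$, equal to $1$ for $|z|\le3R/2$ and to $0$ for $|z|\ge7R/4$. Put
\[
j_\mu(w)=l(\mu)\,j(w/l(\mu)),
\]
and $j_\mu=\id$ where $l=0$. These embeddings are area preserving and equal the identity outside $l(\mu)\Delta_0$. In particular, they depend smoothly on $\mu$ on the \emph{open} half plane.

The pullback of $ds\wedge dt$ under $(w,\mu)\mapsto j_\mu(w)$ has the form $ds\wedge dt+d\mu\wedge dk$. Here $k(w,\mu)$ is smooth, and vanishes outside $l(\mu)\Delta_0$ and where $l$ is locally constant. Therefore
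\[
(w,\mu,\vartheta)\mapsto(j_\mu(w),\mu,\vartheta-k(w,\mu))
\]
is a symplectic embedding. It interpolates between $j\times\id$ and the identity, and its image has full measure in each level of $\mu$. This completes the embedding of $\Int W$.
\end{proof}

Finally, we need a quantitative implicit function theorem. Its qualitative form is due to Vesel\'y and Zaj\'i\v cek \cite{vz}.

\begin{lemma}\label{implicit}
Let $F,P$ be smooth on $[-2a,2a]\times B$, where $B\subset\R^3$ is a closed ball. Suppose that
\[
\pm D^2F\le D^2P,\qquad |\nabla F|,|\nabla P|\le\Lambda,\qquad \partial_sF\ge1/\Lambda .
\]
If $h:B\to[-a,a]$ satisfies $F(h(y),y)=0$, then $\pm D^2h\le D^2P'$ for a smooth function $P'$ whose gradient is bounded in terms of $a$ and $\Lambda$.
\end{lemma}

\begin{proof}
Put $A=\Lambda+2$. Adding a fixed convex function of $s$ to $P$, we may assume that $P_{ss}>0$, that $P_s<A$ for $|s|\le a$, and that $P_s>A$ at $s=2a$. For $\alpha\le A$, define
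\[
P^\alpha(s,y)=\min_{s\le s'\le2a}\big(P(s',y)-\alpha s'\big).
\]
This function is convex and $C^{1,1}$. It equals $P-\alpha s$ where $P_s\ge\alpha$, and it is independent of $s$ where $P_s\le\alpha$. Let $K=2\Lambda$ and $\widetilde P=\int_{-\infty}^Ae^{K\alpha}P^\alpha\,d\alpha$. Splitting the integral at $\alpha=P_s$ shows that $\widetilde P$ is smooth for $|s|\le a$, with bounded gradient, and that
\[
\widetilde P_s=K^{-2}e^{KP_s},\qquad D^2\widetilde P\ge K^{-1}e^{KP_s}D^2P .
\]
Put $\iota(y)=(h(y),y)$ and $\mathsf B=D^2P(D\iota\,\cdot,D\iota\,\cdot)$. Differentiating $F\circ\iota=0$ twice gives $\pm D^2h\le\Lambda\mathsf B$. Hence
\[
D^2(\widetilde P\circ\iota)\ge e^{KP_s}\Big(\frac1K-\frac\Lambda{K^2}\Big)\mathsf B=\frac{e^{KP_s}}{4\Lambda}\mathsf B .
\]
A bounded multiple of $\widetilde P\circ\iota$ is the required $P'$.
\end{proof}

\section{Construction of smooth models}\label{s6}

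\begin{proof}[Proof of Theorem \ref{C}]
We may assume $\partial X\neq\emptyset$. Constants may now depend on $X$.

\emph{Step 1: Approximation.} Cover $\partial X$ by finitely many of the charts in the definition of a DC domain. Patch the functions $x_4-h$ and the vector fields $\partial_{x_4}$ by a partition of unity. We get a defining function $F$ and a smooth vector field $V$ near $\partial X$. In each chart, a cone about $\partial_{x_4}$ points out of $X$. So each of the functions $x_4-h$ has $V$-derivative bounded below by a positive constant, almost everywhere near $\partial X$.

Mollify the functions $h$ before patching, and add small positive constants. This gives smooth functions $F^\nu>F$ which converge uniformly to $F$ and satisfy $dF^\nu(V)\ge c>0$ on a fixed neighbourhood of $\partial X$. They define connected smooth domains $X^\nu\subset\Int X$ with $\vol X^\nu\to\vol X$.

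On small coordinate balls, $\pm D^2F^\nu\le D^2P^\nu$ for smooth convex $P^\nu$, with $\nabla F^\nu$ and $\nabla P^\nu$ uniformly bounded. This property survives sums, multiplication by smooth functions, and smooth changes of coordinates. Indeed, the extra terms in the Hessians are bounded, and are absorbed by adding a multiple of $|x|^2$ to $P^\nu$.

\emph{Step 2: Charts and interpolation.} Fix a metric compatible with $\omega$, and normalize $|V|=1$. Choose Darboux charts $(s,t,z)$ centred at the points of $\partial X$, unitary and with $\partial_s=V$ at the centre, and with uniform bounds on size and derivatives. Let $r>0$ be small; it will be fixed last. Divide the coordinates and defining functions by $r$, and divide the metric and $\omega$ by $r^2$. On any fixed ball, the transition maps are then $O(r)$-close to isometries preserving $\partial_s$ and $\partial_t$.

Choose a maximal $1$-separated set $p_1,\dots,p_N\in\partial X$, and call the chart at $p_j$ \emph{chart $j$}. Choose functions $\chi_j\ge0$ supported in $B(p_j,2)$, with uniformly bounded derivatives and with $\sum\chi_j\le1$, such that equality holds within distance $1/2$ of $\partial X$. Fix $\nu_0$ so that $|F^\nu-F|\le r$ for all $\nu\ge\nu_0$, in the new units. Put
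\[
F_j=F^{\nu_0}+(\chi_1+\dots+\chi_j)(F^\nu-F^{\nu_0}),
\]
and let $X_j$ be the corresponding domain. Then $X_N=X^\nu$, while $X_0$ is independent of $\nu$.

Consider any $F_j$, or any function on the segment between $F_{j-1}$ and $F_j$. Once $r$ is small, its zero set is a graph $s=h(t,z)$ over any fixed ball in any of the charts. We have $|h(0)|\le1$, and the Lipschitz constant is at most some $L\ge1$ that is independent of the ball. By Lemma \ref{implicit}, the Hessian of $h$ is dominated on that ball by the Hessian of a convex function with bounded gradient. This bound depends on the ball, but not on $r$, $\nu$, or $j$.

In chart $j$, let $h_\lambda$, $0\le\lambda\le1$, be the graphs along the segment from $F_{j-1}$ to $F_j$. They differ by $O(r)$, and only over $\{|t|,|z|\le3\}$. Put $R_0=3+20L$. In computing flows, we cut off these Hamiltonians outside $B_{R_0+1}$, which affects none of the trajectories that matter below.

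We will choose a time $t_j\in[-5,-4]$ and start the flows $\varphi^t_\lambda$ of $h_\lambda$ at $t_j$. The discrepancy
\[
\psi_j=(\varphi_0^4)^{-1}\varphi_1^4
\]
has Calabi invariant $c_j=O(r)$. Fix a bump $\beta$ of integral one in $B_1$. By Theorem \ref{E}, applied after a fixed rescaling, there are $m$ and $R_2\ge R_0$, independent of $r,\nu,j,t_j$, such that
\begin{equation}\label{fact}
\varphi_{-c_j\beta}\,\psi_j\ \text{ is a Hofer limit in $\cG_{R_2}$ of products of $m$ commutators.}
\end{equation}

\emph{Step 3: Disjoint slabs.} Choose $R_1$ so that $B(p_j,R_1)$ contains all points within vertical distance $2$ of the graphs over $\{|t|\le6,|z|\le R_0\}$. Colour the indices with a number $n$ of colours, independent of $r$, so that balls $B(p_j,R_1)$ of the same colour are disjoint. Renumber the indices in order of colour. Put $R_3=R_2+3nR_1+2$. In chart $j$, define the slab
\[
S_j=\{|s|\le T,\ |t-t_j|\le2\eta,\ |z|\le10R_3\}.
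\]

We claim that there is $0<\eta<1/(10L)$ such that, for every $T$ and all sufficiently small $r$, the $t_j$ can be chosen to make the slabs disjoint. If $S_i$ meets $S_j$, then the $t$- and $z$-coordinates of $p_i$ in chart $j$ are bounded in terms of $R_3$. Since $\partial X$ is a Lipschitz graph, so is the distance from $p_i$ to $p_j$. Thus each $j$ has at most $n'$ possible competitors $i$, where $n'$ is independent of $T$ and $r$. Take $\eta=1/(100n'L)$. Choose the $t_j$ successively, at distance at least $5\eta$ from the $t$-coordinates of the centres of the earlier competing slabs. The description of the transition maps proves the claim.

The height $T$ will be a large constant, fixed in Step 5, after which we fix $r$. Put $I_j=[t_j-\eta,t_j+\eta]$. Suppose that a domain is given in $S_j$ by $s\le h$. To \emph{insert} a Hamiltonian $\kappa$ supported in $\Int I_j\times B_{4R_3}$ means to replace $h$ by $h\#\kappa$, with the flow of $h$ started at $t_j$.

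\emph{Step 4: Moving the discrepancies into the slabs.} We show by downward induction on $j$ that $X^\nu$ is symplectomorphic to $X_j$ with Hamiltonians $\kappa_i$ inserted in the slabs $S_i$ for $i>j$. These will satisfy $|\kappa_i|\le1$ and generate $(g_i)_*\psi_i$, where $g_i:\overline B_{R_2}\to B_{R_3}$ is an area preserving embedding whose image contains the support of $\kappa_i$.

Consider the passage from $j$ to $j-1$, at first ignoring the earlier insertions. The Hamiltonian $(h_1-h_\lambda)\circ\varphi^t_\lambda$, for $t\in[-4,4]$, generates $(\varphi^4_\lambda)^{-1}\varphi_1^4$. Compress its time interval to $I_j$, and call the result $\kappa^\lambda$. Then $\kappa^1=0$, the Hamiltonian $\kappa^0$ generates $\psi_j$, and $|\kappa^\lambda|=O(r/\eta)\le1$. The flow of $h_\lambda\#\kappa^\lambda$ across $[-6,4]$ is independent of $\lambda$.

Lemma \ref{slide} gives functions $a_\lambda$ on the resulting family of closed hypersurfaces, supported in $B(p_j,R_1)$. In each slab $S_i$ with $i\ne j$, these hypersurfaces are graphs in chart $i$. Since the slabs are disjoint, we can extend $a_\lambda$ to a Hamiltonian $A_\lambda$ on $M$ which is independent of the coordinate $s$ of chart $i$ on each such $S_i$. Its flow, from $\lambda=1$ to $\lambda=0$, carries $X_j$ to $X_{j-1}$ with $\kappa^0$ inserted.

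Within $S_i$, this flow preserves $t$, commutes with translation in $s$, and takes graphs to graphs and characteristics to characteristics. Let $g$ be the area preserving map it induces on the $z$-coordinate at time $t_i$. It follows that the insertion of $\kappa_i$ is carried to the insertion of $\kappa_i\circ g^{-1}$. This preserves the bound $|\kappa_i|\le1$.

It remains to check that the discs carrying the $\kappa_i$ stay well inside their slabs. A point of the graph in $S_i$ moves only while it lies in $B(p_j,R_1)$, and it cannot leave that ball during this step. So it moves by at most $3R_1$ in the coordinates of chart $i$ during all the steps of one colour. The choice of $R_3$ therefore suffices, and the induction is complete.

\emph{Step 5: Standard factors.} Extend each $g_i$ to an element of $\cG_{R_3}$. Pass to a subsequence of $\nu$ along which all the $c_i$ converge, say to $c_i^\infty\in[-1,1]$. Fix $b\in\cG_{4R_3}$ displacing $\overline B_{R_3}$. For $u,v\in\cG_{R_3}$ we have the classical identity (compare \cite{eps})
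\[
[u,v]=[[u,b],v]=(ubu^{-1})\;b^{-1}\;(vbv^{-1})\;(vub^{-1}u^{-1}v^{-1}).
\]
By \eqref{fact}, the map $(g_i)_*\psi_i$ is therefore, up to a Hofer error tending to zero with $\nu$, a product of $4m+1$ conjugates of maps independent of $\nu$. These maps are $b^{\pm1}$ and $\varphi_{c_i^\infty\beta}$, and the conjugating maps lie in $\cG_{R_3}$.

Divide $I_i$ into $4m+2$ equal intervals. Generate the $4m+1$ fixed maps, in the appropriate order, by Hamiltonians $\beta_{ik}$ supported in $B_{4R_3}$ and in the middle thirds of the first $4m+1$ intervals. Then $(g_i)_*\psi_i$ is generated by
\[
\kappa_i'=\sum_k\beta_{ik}\circ(u^\nu_{ik})^{-1}+E_i^\nu,\qquad u^\nu_{ik}\in\cG_{R_3}.
\]
Here $E^\nu_i$ is supported in the last interval. After reparametrizing time, we may assume that it tends uniformly to zero.

For large $\nu$, all the $\kappa'_i$ are bounded by a constant $T_0\ge1$ depending only on $m$, $R_3$, and $\eta$. Choose $T$ so large that $S_i$ contains the image under $f_h$ of the box
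\[
\{|s|\le6T_0,\ t\in I_i,\ |z|\le9R_3\},
\]
where $h$ is the graph function of $X_0$. This choice is independent of $r$, which we now fix. In the coordinates given by $f_h$, the domain $X_0$ is $\{s\le0\}$, and inserting $\kappa$ replaces it by $\{s\le\kappa\}$. By Lemma \ref{depth}, $X^\nu$ is symplectomorphic to the domain $Y^\nu$ obtained from $X_0$ by inserting the $\kappa'_i$.

\emph{Step 6: The model.} Let $Y$ be obtained from $X_0$ by inserting the Hamiltonians $\sum_k\beta_{ik}$. It is smooth, connected, and independent of $\nu$. Since $\vol Y^\nu-\vol Y=\sum_i\iint E_i^\nu$ tends to zero, we have $\vol Y=\vol X$.

For each $(i,k)$, choose an arc $\Gamma_{ik}$ as in Lemma \ref{slit}, lying in the $k$-th time interval and enclosing the region affected by $\beta_{ik}$. Take $R=4R_3$, and put
\[
Y^\circ=\Int Y\setminus\bigcup_{i,k}(\Gamma_{ik}\times\overline B_R).
\]
Apply $\id\times u^\nu_{ik}$ on the side of each slit that contains the graph of $\beta_{ik}$, and apply the identity elsewhere. This is smooth on $Y^\circ$, because the $u^\nu_{ik}$ are compactly supported in $B_R$. It embeds $Y^\circ$ symplectically into the domain obtained from $Y^\nu$ by omitting the $E^\nu_i$, and it is the identity over the time intervals supporting the $E_i^\nu$.

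Since $E_i^\nu\to0$ uniformly, every compact subset of $Y^\circ$ embeds into $Y^\nu\cong X^\nu\subset\Int X$ for large $\nu$. Finally, apply Lemma \ref{slit} to all the slits, using disjoint boxes. We obtain a compact, connected symplectic manifold $W$ with smooth boundary whose interior embeds into $Y^\circ$ with full measure. This is the required model.
\end{proof}

\section{Bounding the subleading asymptotics}\label{s7}

\begin{proof}[Proof of Theorem \ref{D}]
We follow \cite[\S10]{edt}. Both sequences of capacities are monotone under symplectic embeddings, scale with the symplectic form, and satisfy $c_{k+l}(U\sqcup U')\ge c_k(U)+c_l(U')$. It is shown in \cite[\S10]{edt} that the asserted asymptotics hold for finite disjoint unions of balls, on which the two sequences agree.

By Theorem \ref{A}, each component of $X$ is filled by finitely many balls of fixed sizes, after scaling them by any factor less than one. Hence $c_k(X)\ge2\sqrt{\vol(X)k}-O(1)$.

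For the upper bound, take a closed ball $B$ containing $X$ in its interior. Then $X'=B\setminus\Int X$ is also a DC domain. Let $Z$ be a finite disjoint union of balls filling $X'$ in the same sense, and put $l=\lfloor k\vol(X')/\vol(X)\rfloor$. Then
\[
c_k(X)\le c_{k+l}(B)-c_l(Z)=2\sqrt{\vol(B)(k+l)}-2\sqrt{\vol(X')\,l}+O(1)=2\sqrt{\vol(X)k}+O(1).\qedhere
\]
\end{proof}

\end{document}
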